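\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\rv}{\mathfrak{v}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\net}{\mathcal{N}}
\newcommand{\tmu}{\tilde\mu}

\title{Nearly geodesic hypersurfaces are filling,\\ with polynomial bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed hyperbolic $n$-manifold, $n\geq3$, and put $Q=2+\vol(M)+1/\inj(M)$. We prove that a primitive closed hypersurface with principal curvatures at most $Q^{-A}$ in absolute value and volume at least $Q^A$ is strongly filling, where $A$ depends only on $n$. Examples show that both bounds are optimal up to the value of $A$. This makes theorems of Han, Al Assal--Lowe and Han--Jiang effective and uniform in $M$. We also prove that closed totally geodesic hypersurfaces equidistribute with an exponent depending only on $n$. The proofs use neither Ratner's theorems nor a spectral gap.
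\end{abstract}

\section{Introduction}

Let $M=\Gamma\backslash\Hn$ be a closed orientable hyperbolic manifold of dimension $n\geq 3$, and set
\[
Q=Q(M)=2+\vol(M)+\inj(M)^{-1}.
\]
A \emph{hypersurface} $S$ is a smooth immersion into $M$ of a closed connected oriented $(n-1)$-manifold. It is \emph{$\epsilon$-geodesic} if its principal curvatures lie in $[-\epsilon,\epsilon]$; we always take $\epsilon\leq1/2$. Its lifts to $\Hn$ are called \emph{sheets}. Following Rubinstein--Sageev \cite{RS}, $S$ is \emph{strongly filling} if any two distinct points of $\partial\Hn$ are separated by the limit set of some sheet. This depends only on the class $[S]$ modulo homotopy and commensurability. It implies that $[S]$ is \emph{filling}: every representative meets every essential loop of $M$.

Let $k_S$ be the index of $\pi_1(S)$ in the stabilizer in $\Gamma$ of its limit set. We call $S$ \emph{primitive} if $k_S=1$, and we call $\rv(S)=\vol(S)/k_S$ the \emph{reduced volume}. For $n=3$ it is comparable to the \emph{genus} of $[S]$, the least genus of an orientable representative.

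Han \cite{Han} proves that for $n=3$ there is an $\epsilon_0(M)>0$ such that every $(1+\epsilon_0)$-quasi-Fuchsian class is strongly filling, apart from finitely many totally geodesic ones. Han--Jiang \cite{HJ} extend this to all dimensions. Both proofs pass to a limit and apply the theorems of Ratner, Shah and Mozes--Shah, so they give no estimate for $\epsilon_0$. Our main theorem gives a polynomial threshold.

\begin{theorem}\label{main}
For each $n\geq3$ there is a constant $A$ such that, in every closed hyperbolic $n$-manifold, every $Q^{-A}$-geodesic hypersurface with $\rv(S)\geq Q^A$ is strongly filling. For $n=3$, every $(1+Q^{-A})$-quasi-Fuchsian class of genus at least $Q^A$ is strongly filling.
\end{theorem}

Throughout, $A$ denotes a sufficiently large constant depending only on $n$.

\begin{cor}\label{embedded}
An embedded $Q^{-A}$-geodesic hypersurface has volume less than $2Q^A$.
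\end{cor}

The next theorem shows that neither bound in Theorem \ref{main} can be relaxed to a subpolynomial one, however much the other is strengthened.

\begin{theorem}\label{sharp}
For each $n\geq3$ there are $a>0$ and finite covers $M_j$ of one closed hyperbolic $n$-manifold, with $Q_j=Q(M_j)\to\infty$, such that each $M_j$ contains
\begin{enumerate}
\item an embedded totally geodesic hypersurface of reduced volume at least $Q_j^a$, and
\item embedded $Q_j^{-a}$-geodesic hypersurfaces of arbitrarily large reduced volume.
\end{enumerate}
None of these hypersurfaces is filling.
\end{theorem}

The exceptions in Theorem \ref{main} are only asserted to have bounded volume. If they are required to be totally geodesic, as in \cite{Han}, we obtain the following.

\begin{theorem}\label{gap}
Let $n=3$. Every $(1+\epsilon_0)$-quasi-Fuchsian class in $M$ is either strongly filling or totally geodesic of genus less than $Q^A$, where one may take
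\begin{enumerate}
\item $\epsilon_0=\exp(-\exp(Q^A))$ for arbitrary $M$;
\item $\epsilon_0=(2d)^{-B}$ if $M$ is a degree $d$ cover of $M_0$, with $B$ depending only on $M_0$.
\end{enumerate}
\end{theorem}

By Theorem \ref{sharp}, part (2) is optimal up to the value of $B$. We do not know the true order of $\epsilon_0$ in part (1). We have not tried to optimize $A$, and we do not treat cusps.

Theorem \ref{main} comes from the case $\rho=1/Q$ of the next result, which quantifies the density theorems of Han \cite{Han} and Al Assal--Lowe \cite{AL} for closed manifolds.

\begin{theorem}\label{dense}
Let $0<\rho\leq1/Q$, and let $S$ be $\rho^A$-geodesic with $\rv(S)\geq\rho^{-A}$. Then the tangent hyperplanes of $S$ are $\rho$-dense in the Grassmann bundle of $M$, every component of $M-S$ has diameter at most $\rho$, and $S$ is strongly filling.
\end{theorem}

Nearly geodesic surfaces need not equidistribute: Al Assal \cite{AA} shows that almost all of their area can accumulate on one totally geodesic surface. For totally geodesic hypersurfaces we do get equidistribution. Let $\mu_X$ be the normalized volume of the oriented frame bundle $X$ of $M$, and $\mu_S$ that of the bundle of frames adapted to $S$.

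\begin{theorem}\label{equi}
If $S$ is totally geodesic, then for every Lipschitz function $f$ on $X$,
\[
|\mu_S(f)-\mu_X(f)|\leq Q^A\,\rv(S)^{-1/A}\,\|f\|_{\Lip}.
\]
\end{theorem}

The proof of Theorem \ref{dense} has three steps. First, we reweight the volume of $S$ by capping the mass of each bundle of nearly coincident sheets. Two large bundles cannot run close to each other, so the weight varies slowly and the new measure is almost invariant under $SO_0(n-1,1)$. Second, sheets that are $\sigma$-close somewhere have limit spheres that are tangent up to an error $\sigma^2$, and a sphere is locally determined by $n$ tangent spheres in general position. This turns transversal dimension $s$ at scale $\sigma^2$ into dimension $n-2+2s/n$ at scale $\sigma$. Iteration gives dimension close to $n$. Third, a commutator identity makes such a measure almost invariant under all of $SO_0(n,1)$, hence almost uniform.

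\subsection{The motivations from effective rigidity}

For a fixed $M$, a polynomial rate in Theorem \ref{equi} is known. For arithmetic $M$ it comes from \cite{EMV,EMMV}, and otherwise there are only finitely many totally geodesic hypersurfaces \cite{BFMS,MM}. The closest uniform result is due to Lindenstrauss--Mohammadi \cite[Theorem 1.3]{LM}. They prove polynomial density of closed totally geodesic surfaces without assuming arithmeticity, with an exponent that deteriorates with the spectral gap of $M$. See Ohm--Sanchez \cite{OS} for higher dimensions. These works concern exact orbits. Our results allow curvature, and the exponents do not depend on $M$.

The scheme of first raising dimension and then deducing uniform distribution is that of \cite{LM} and the works cited there. The use of almost invariant measures follows \cite{EMV}. Lemma \ref{expansion} is related to the isolation estimates of Mohammadi--Oh \cite{MO}. The tangency count in Lemma \ref{bootstrap} adapts the three-circle argument of Marstrand \cite{Mar} and Kolasa--Wolff \cite{KW}. The commutator identity is a quantitative form of the Mautner phenomenon.

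Section \ref{prelim} collects basic estimates. Section \ref{proofs} proves Theorems \ref{main}, \ref{dense} and \ref{equi} and Corollary \ref{embedded}. Section \ref{arith} proves Theorems \ref{gap} and \ref{sharp}.

\section{Preliminaries}\label{prelim}

\subsection{Conventions}

Constants $c,C>0$ depend only on $n$ and may change from line to line. We write $a\lesssim b$ for $a\leq Q^Cb$. A positive number is \emph{small} if it is at most $Q^{-C}$ for a sufficiently large $C$. By volume packing, $M$ has diameter $\lesssim1$, and a ball of bounded radius in $\Hn$ contains $\lesssim1$ points of any $\Gamma$-orbit.

We use the hyperboloid model $\Hn\subset\R^{n,1}$, with standard basis $e_0,\dots,e_n$, and put $o=e_0$ and $\nn=e_n$. Co-oriented hyperplanes correspond to points of $\mathcal D=\{v:\langle v,v\rangle=1\}$. Each $z\in\Hn$ defines a Euclidean norm by
\[
|v|_z^2=\langle v,v\rangle+2\langle v,z\rangle^2,\qquad\text{and}\qquad |v|_{z'}\leq e^{d(z,z')}|v|_z .
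\]
We write $|v|=|v|_o$. For $u,v\in\mathcal D$ we have
\begin{equation}\label{quadratic}
\langle v-u,u\rangle=-\tfrac12\langle v-u,v-u\rangle .
\end{equation}

\subsection{Nearly geodesic hypersurfaces and fillingness}\label{sheets}

Let $S$ be $\epsilon$-geodesic. We use the following standard facts \cite{Eps,ES}. The immersion is $\pi_1$-injective. Each sheet $P$ is a properly embedded quasiconvex disk whose limit set $\partial P$ is a topological $(n-2)$-sphere. If $\nu$ is its unit normal, then
\[
(p,t)\mapsto z=p\cosh t+\nu(p)\sinh t
\]
is a diffeomorphism $P\times\R\to\Hn$. We index the sheets by $\Gamma/\pi_1(S)$, so they are counted with multiplicity. They form a locally finite family, and exactly $k_S$ of them have limit set $\partial P$.

Extend the normal to $\Hn$ by $\nu_P(z)=\nu(p)\in\mathcal D$. Then $\langle z,\nu_P(z)\rangle=\sinh t$, where $t$ is the signed distance to $P$. We have $|dz|\geq(\cosh t-\epsilon|\sinh t|)|dp|\geq|dp|/2$. The vector $d\nu$ has length at most $\epsilon|dp|$ and is orthogonal to $p$ and $\nu$. Hence
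\begin{equation}\label{normal}
\langle z,d\nu_P\rangle=0,\qquad |d\nu_P|_z\leq2\epsilon|dz|,\qquad |\nu_P(z)-\nu_P(z')|_z\leq2\epsilon e^{d(z,z')}.
\end{equation}
Since $z\mapsto p$ is $2$-Lipschitz and $P$ has pinched negative curvature, $P\cap B(z,R+1)$ has volume between $c$ and $C$ whenever $d(z,P)\leq R\leq10$.

Let $n=3$. A class is \emph{$(1+\epsilon)$-quasi-Fuchsian} if its limit set is a $(1+\epsilon)$-quasicircle. Every surface in it is homotopic to a minimal surface \cite{SY,SU}, which is $C\epsilon$-geodesic when $\epsilon\leq c$ by Seppi \cite{Sep}. Conversely, an $\epsilon$-geodesic surface is $(1+C\epsilon)$-quasi-Fuchsian \cite{Eps}. The Gauss equation and Gauss--Bonnet show that $\rv(S)$ is comparable to the genus of $[S]$.

\begin{lem}\label{crossing}
Let $\epsilon\leq\rho\leq1/20$ with $\rho>0$. Let $z(t)$ be a unit speed geodesic and $P$ a sheet with $|\nu_P(z(0))-z'(0)|_{z(0)}\leq\rho$. Then $P$ separates $z(-t)$ from $z(t)$ for all $t\geq2\rho$, and $\partial P$ separates $z(-\infty)$ from $z(\infty)$.
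\end{lem}

\begin{proof}
Put $u(t)=\langle z(t),\nu_P(z(t))\rangle$. By \eqref{normal}, $u'=\langle z',\nu_P\rangle$ and $|u''-u|\leq2\epsilon$. Also $|u(0)|\leq\rho$ and $u'(0)\geq1-\rho$. So for $t\geq0$,
\[
\pm u(\pm t)\geq(1-\rho)\sinh t-\rho\cosh t-2\epsilon(\cosh t-1)\geq(1-4\rho)\sinh t-\rho .
\]
This gives the first claim, and shows that the two rays diverge from $P$ on opposite sides. By quasiconvexity their endpoints are not in $\partial P$. The side of $P$ is a locally constant function on $\partial\Hn-\partial P$, which gives the second claim.
\end{proof}

\begin{lem}\label{emb}
If $S$ is embedded, then $k_S\leq2$, and $S$ is neither filling nor strongly filling.
\end{lem}

\begin{proof}
The sheets are disjoint. Those with a given limit set are therefore linearly ordered. The stabilizer permutes them transitively and preserves or reverses the order, so there are at most two. A parallel copy of $S$ contains essential loops missing $S$. Finally, no $\partial P'$ separates two points of $\partial P$, since $P$ would then meet both sides of $P'$.
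\end{proof}

\subsection{Almost invariant measures on the frame bundle}

Let $G=SO_0(n,1)$, with a left-invariant metric, and let $H\cong SO_0(n-1,1)$ be the stabilizer of $\nn$. Then $X=\Gamma\backslash G$. The oriented frame bundle $FS$ maps to $X$ by taking the normal as last vector. We write $(g\cdot f)(x)=f(xg)$, and $\|f\|_{\Lip}$ for the sum of $\sup|f|$ and the Lipschitz constant of $f$.

A probability measure $\mu$ on $X$ is \emph{$\beta$-invariant} if $|\mu(Yf)|\leq\beta\|f\|_{\Lip}$ for all smooth $f$ and all unit vectors $Y$ in the Lie algebra $\mathfrak h$. Integrating along a polar decomposition of $h\in H$ gives
\begin{equation}\label{inv}
|\mu(h\cdot f)-\mu(f)|\leq C\beta\|h\|^C\|f\|_{\Lip}.
\end{equation}
Let $\tmu$ be the $\Gamma$-invariant lift of $\mu$ to $G$. By summing over $\Gamma$, \eqref{inv} holds for $\tmu$, with $\lesssim$, for functions on $G$ supported in a ball of bounded radius.

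For $x=\Gamma g$, define a measure on $\mathcal D$, of total mass $\lesssim1$, by
\[
\lambda_x(W)=\tmu\{g':\ d(go,g'o)\leq1,\ g^{-1}g'\nn\in W\}.
\]
It records the hyperplanes passing near $x$. Put
\[
D_\sigma(x)=\lambda_x\{|v-\nn|\leq\sigma\},\qquad E_\sigma(x)=\lambda_x\{\sigma\leq|v-\nn|\leq2\sigma\}.
\]

Fix Lipschitz functions $\chi_1,\chi_2:G\to[0,1]$, with $\chi_i(g)=1$ if $d(o,go)\leq i/2$ and $\chi_i(g)=0$ if $d(o,go)\geq i$. For a Lipschitz function $\psi:\mathcal D\to[0,1]$, set
\[
\widehat\psi(\Gamma g)=\int\psi(g^{-1}g'\nn)\,\chi_2(g^{-1}g')\,d\tmu(g').
\]
Then $\widehat\psi(x)\geq\lambda_x(\psi)$ and $\|\widehat\psi\|_{\Lip}\lesssim\|\psi\|_{\Lip}$. The next lemma transports mass along hyperplanes.

\begin{lem}\label{holonomy}
Let $\mu$ be $\beta$-invariant and $h\in H$. If $|hv-\nn|\leq1/10$ for all $v\in\supp\psi$, then
\[
\widehat\psi(xh)\leq C\lambda_x(h\supp\psi)+Q^C\beta\|h\|^C\|\psi\|_{\Lip}.
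\]
\end{lem}

\begin{proof}
After conjugating $\Gamma$, assume $x$ is the identity coset. The function $F(g)=\psi(h^{-1}g\nn)$ is right $H$-invariant. If $F(g)\neq0$, the hyperplane $gHo$ passes within $1/10$ of $o$, so $\int_H\chi_1(gb)\,db\geq c$. Hence
\[
c\,\widehat\psi(xh)\leq\int_H\int F(g)\chi_2(h^{-1}g)\chi_1(gb)\,d\tmu(g)\,db .
\]
Only $b$ with $\|b\|\leq C\|h\|$ contribute. By \eqref{inv}, replacing $g$ by $gb^{-1}$ in the integrand costs at most the stated error. Since $H$ is unimodular, $\int_H\chi_2(h^{-1}gb^{-1})\,db\leq C$ for all $g$. What remains is at most $C\int F\chi_1\,d\tmu\leq C\lambda_x(h\supp\psi)$.
\end{proof}

Let $C_0=C_0(n)\geq1$ be the constant of Lemma \ref{bootstrap} below. We call $\mu$ \emph{$\alpha$-diffuse} if it is $\alpha^{C_0}$-invariant and $D_\alpha(x)\leq\alpha^{1/4}$ for all $x\in X$.

\section{Strongly filling hypersurfaces in hyperbolic manifolds}\label{proofs}

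\subsection{A large nearly geodesic hypersurface carries a diffuse measure}\label{weights}

In this subsection $r$ is small and $S$ is $\epsilon$-geodesic with $\epsilon\leq r^2$. Given $y\in\Hn$, we regard a sheet $P$ as the point $\nu_P(y)$ of the Euclidean space $(\R^{n,1},|\cdot|_y)$, and speak of distances, balls and cubes \emph{at $y$}.

Let $\net\subset\Hn$ be the preimage of a maximal $1$-separated subset of $M$. It has $\lesssim1$ orbits. At each $y\in\net$ partition $\R^{n,1}$ into cubes of diameter $r$, equivariantly under $\Gamma$. For a cube $J$ at $y$, let $\#J$ be the number of sheets $P$ in $J$ with $d(y,P)\leq2$. Define
\[
L(m)=\sum_{J\bmod\Gamma}\min(m,\#J).
\]
The function $L$ is continuous, nondecreasing and bounded, and $L(m)/m$ is nonincreasing. By Section \ref{sheets}, $\vol(S)\lesssim L(\infty)\lesssim\vol(S)$.

Let $m(\sigma)$ be the largest $m\geq0$ with the following property. There are $y\in\Hn$ and two families $\mathcal A,\mathcal B$ of $m$ sheets each, all with $d(y,P)\leq10$, such that at $y$ the distance from any member of $\mathcal A$ to any member of $\mathcal B$ lies in $[\sigma/10,2\sigma]$.

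\begin{lem}\label{core}
Let $\sigma\geq r$. Consider a family of sheets with $d(y,P)\leq10$ that lies in a ball of radius $\sigma$ at $y$. It has a subfamily, called its \emph{core}, that lies in a ball of radius $r$ and omits at most
\[
m^*(\sigma)=C\sum_{j\geq0,\ 2^{-j}\sigma\geq r}m(2^{-j}\sigma)
\]
members.
\end{lem}

\begin{proof}
Cover the ball by $C$ balls of radius $\sigma/20$, and let $B_0$ contain the most members. Each of these balls at distance at least $\sigma/10$ from $B_0$ contains at most $m(\sigma)$ members. The other balls lie in one ball of radius $\sigma/2$. Now iterate.
\end{proof}

\begin{lem}\label{expansion}
If $r\leq\sigma\leq c$, then $m(\sigma)\lesssim\sigma^{1/2}L(m(\sigma))$.
\end{lem}

\begin{proof}
Take $y,\mathcal A,\mathcal B$ realizing $m=m(\sigma)\geq1$. Choose coordinates in which the projection of $y$ to one sheet of $\mathcal A$ is $o$, with normal $\nn$. By \eqref{normal}, $|\nu_P(o)-\nn|\leq C\sigma$ for all $P\in\mathcal A\cup\mathcal B$. For $(P,P')\in\mathcal A\times\mathcal B$, the vector $w=\nu_P(o)-\nu_{P'}(o)$ satisfies $c\sigma\leq|w|\leq C\sigma$, and $|\langle w,\nn\rangle|\leq C\sigma^2$ by \eqref{quadratic}.

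Let $e^t=c_1/\sigma$. For $\theta$ in the unit sphere $S^{n-2}$ of $\operatorname{span}(e_1,\dots,e_{n-1})$, put $z_\theta=o\cosh t+\theta\sinh t$. For a suitable constant $c_1>0$, \eqref{normal} shows that all our sheets pass within $1$ of every $z_\theta$. For each pair $(P,P')$, a set of $\theta$ of measure at least $c$ satisfies $|\langle w,o+\theta\rangle|\geq c\sigma$, and hence $|w|_{z_\theta}\geq|\langle w,z_\theta\rangle|\geq c$. A unit ball contains $z_\theta$ only for a set of $\theta$ of measure at most $C\sigma^{n-2}$. So there are at least $cm^2\sigma^{2-n}$ triples $(P,P',y')\in\mathcal A\times\mathcal B\times\net$ with
\[
d(o,y')\leq t+1,\qquad d(y',P)\leq 2,\qquad d(y',P')\leq2,\qquad |w|_{y'}\geq c .
\]
Assign to each triple the pair of cubes at $y'$ containing $P$ and $P'$.

Suppose $\gamma\in\Gamma$ carries the cubes of $(P_1,P_1',y_1)$ to those of $(P_2,P_2',y_2)$. We claim that $d(o,\gamma o)\leq C$. We have $\gamma y_1=y_2$, and by \eqref{normal}
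\[
|\gamma w_1-w_2|_{y_2}\leq2r+C\epsilon e^t\leq C\sigma .
\]
For $z\neq y_2$ let $\xi(z)$ be the null vector $y_2+\theta(z)$, where $\theta(z)$ is the unit vector at $y_2$ pointing to $z$. Diagonalizing the translation from $y_2$ to $z$ shows that, at $y_2$, any vector $w$ is within $|w|_z$ of the line $\R\xi(z)$. Now $|w_2|_o\leq C\sigma$ and $|\gamma w_1|_{\gamma o}\leq C\sigma$. So $w_2$, whose norm at $y_2$ is at least $c$, is within $C\sigma$ of both $\R\xi(o)$ and $\R\xi(\gamma o)$. Thus $o$ and $\gamma o$ subtend an angle at most $C\sigma$ at $y_2$. Both are at distance $\log(1/\sigma)+O(1)$ from $y_2$, because $c\leq|w_i|_{y_i}\leq C\sigma e^{d(o,y_i)}$. This proves the claim.

Consequently each $\Gamma$-orbit of pairs of cubes $(J,J')$ occurs at $\lesssim1$ points $y'$. At each of them it accounts for at most $\min(m,\#J)\min(m,\#J')$ triples. Summing gives $m^2\sigma^{2-n}\lesssim L(m)^2$, and $n\geq3$.
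\end{proof}

\begin{prop}\label{diffuse}
Let $\alpha$ be small and $r=\alpha^{2C_0+2}$. If $S$ is $r^2$-geodesic and $\rv(S)\geq r^{-n-1}$, then the image of $FS$ supports an $\alpha$-diffuse measure.
\end{prop}

\begin{proof}
\emph{Step 1: the choice of a cap.} We first show that $m(r)\geq1$. Otherwise, for any two sheets, the function $p\mapsto|\nu_P(p)-\nu_{P'}(p)|_p$ on $P$ never equals $r$. If it is less than $r$ somewhere, it is so everywhere. Then $P$ stays within $1$ of $P'$, so $\partial P\subset\partial P'$, and the two spheres are equal by invariance of domain. Subdividing each cube into $C$ pieces and using \eqref{normal}, we get $\#J\leq Ck_S$. At each $y\in\net$ at most $Cr^{-n}$ cubes have $\#J>0$. Hence $\rv(S)\lesssim r^{-n}$, a contradiction.

Put $K=\alpha^{-1/3}$. By Lemma \ref{expansion}, $L(1)\geq L(m(r))/m(r)\geq K$. So there is a $\tau\geq1$ with
\[
L(\tau)=K\tau .
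\]
Let $r\leq\sigma\leq C\alpha$. If $m(\sigma)\geq\tau$, then $K\geq L(m(\sigma))/m(\sigma)\gtrsim\alpha^{-1/2}$, which is false. Hence $m(\sigma)<\tau$, and Lemma \ref{expansion} gives $m(\sigma)\lesssim\sigma^{1/2}K\tau$. The same bound follows for $m^*(\sigma)$. With $b=10^4$, we obtain
\begin{equation}\label{mstar}
m^*(C\alpha)\leq\tau,\qquad m_0:=m^*(4b^2r)\lesssim r^{1/2}K\tau,\qquad m_0\leq\tau/2 .
\end{equation}

\emph{Step 2: the weight.} For $y\in\net$, let $N_y(P)$ be the number of sheets within $br$ of $P$ at $y$. Choose a smooth equivariant partition of unity $(\zeta_y)_{y\in\net}$ on $\Hn$, with $\zeta_y$ supported in $B(y,5)$, $\zeta_y\gtrsim1$ on $B(y,4)$, and $|\nabla\zeta_y|\lesssim1$. Put
\[
\varphi_y(P)=\min\Bigl(1,\frac{\tau}{N_y(P)}\Bigr),\qquad \varphi(p)=\sum_{y\in\net}\zeta_y(p)\varphi_y(P)\quad(p\in P).
\]
Then $\varphi$ descends to $S$. Let $\mu$ be the image in $X$ of the volume of $FS$, weighted by $\varphi$ and normalized.

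\emph{Step 3: $\int_S\varphi\gtrsim K\tau$.} Let $J$ be a cube at $y$. We claim that the sheets within $3br$ of $J$ and with $d(y,P)\leq3$ have total $\varphi_y$-weight at least $\frac12\min(\tau,\#J)$. This is clear if every sheet counted by $\#J$ has weight $1$. Otherwise one of them, $P$, has $N_y(P)>\tau$. Consider the sheets within $3br$ of $P$. Their core has $\ell\geq\tau-m_0\geq\tau/2$ members, and it meets the ball of radius $br$ about $P$. So each member $P'$ of the core has $N_y(P')\leq\ell+m_0\leq2\ell$, and the core has weight at least $\tau/2$. This proves the claim.

These neighborhoods of cubes have bounded overlap, and $\int_P\zeta_y\gtrsim1$ if $d(y,P)\leq3$. Summing over $J$ gives $\int_S\varphi\gtrsim L(\tau)$.

\emph{Step 4: $\int_S|\nabla\varphi|\lesssim Km_0$.} Since $\sum_y\nabla\zeta_y=0$, it suffices to prove that for $y,y'\in\net$ with $d(y,y')\leq6$,
\begin{equation}\label{flux}
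\sum_{P:\ d(y,P)\leq1}|\varphi_y(P)-\varphi_{y'}(P)|\leq CKm_0 .
\end{equation}
We measure all distances at $y$. By \eqref{normal}, both $N_y(P)$ and $N_{y'}(P)$ count all sheets within $2r$ of $P$, and only sheets within $b^2r$ of $P$. If the summand is nonzero, more than $\tau$ sheets lie within $b^2r$ of $P$. Then $P$ is within $2b^2r$ of the center of a cube with $\#J\geq c\tau$. There are at most $L(\tau)/(c\tau)=CK$ such cubes.

Fix one, and consider the sheets within $4b^2r$ of its center. Let their core have $\ell$ members. The sheets outside the core contribute at most $m_0$ to \eqref{flux}. If $P$ is in the core and within $2b^2r$ of the center, then $N_y(P)$ and $N_{y'}(P)$ both lie in $[\ell,\ell+m_0]$, so $P$ contributes at most $m_0/\ell$. Each cube therefore accounts for at most $2m_0$, which proves \eqref{flux}.

\emph{Step 5: $\mu$ is diffuse.} A unit vector $Y\in\mathfrak h=\mathfrak{so}(n-1)\oplus\R^{n-1}$ defines a vector field on $FS$, the sum of a vertical field and a standard horizontal field. This field preserves volume. By the Gauss--Weingarten equations, its image in $X$ differs from $Y$ by at most $C\epsilon$. Integration by parts shows that $\mu$ is $\beta$-invariant with
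\[
\beta\leq C\epsilon+C\,\frac{\int_S|\nabla\varphi|}{\int_S\varphi}\lesssim r^{1/2}K=\alpha^{C_0+2/3}.
\]

Next consider sheets with $d(y,P)\leq5$ that lie in a ball of radius $C\alpha$ at $y\in\net$. Their core has $\varphi_y$-weight at most $\tau$ by definition of $\varphi_y$, and at most $\tau$ sheets lie outside the core by \eqref{mstar}. Only $\lesssim1$ points $y$ contribute to $D_\alpha(x)$, and by \eqref{normal} each contributes through one such family. By Step 3, $D_\alpha(x)\lesssim1/K=\alpha^{1/3}$. Since $\alpha$ is small, $\mu$ is $\alpha$-diffuse.
\end{proof}

\subsection{A diffuse measure has nearly full dimension}

\begin{lem}\label{bootstrap}
There is a constant $C_0=C_0(n)$ with the following property. Let $\sigma$ be small, let $\mu$ be $\sigma^{C_0}$-invariant, and let $\sigma^{1/(4n)}\leq p\leq1$ and $\Lambda\geq\sigma^{2n}$. If $\mu\{D_{\sigma^2}>\Lambda\}\leq p/8$, then
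\[
\mu\bigl\{E_\sigma>(Q/p)^C\sigma^{n-2}\Lambda^{1/n}\bigr\}\leq2np .
\]
\end{lem}

\begin{proof}
Let $\xi=e_0+e_1$. Let $a_t\in H$ multiply $e_0\pm e_1$ by $e^{\pm t}$ and fix $e_2,\dots,e_n$. With $w_+=(w_0+w_1)/2$, we have $a_tw=e^tw_+\xi+O(|w|)$ for $t\geq0$. Choose $2(n-1)$ elements $k_0$ of $SO(n-1)\subset H$, sending $e_1$ to $\pm e_1,\dots,\pm e_{n-1}$. If $v\in\mathcal D$ and $\sigma\leq|v-\nn|\leq2\sigma$, then by \eqref{quadratic} one of them has $|(k_0^{-1}(v-\nn))_+|\geq2c\sigma$. So $E_\sigma$ is at most a sum of $2(n-1)$ functions $\widehat\psi$, where $\|\psi\|_{\Lip}\leq C/\sigma$ and
\[
\supp\psi\subset\{v:\ |v-\nn|\leq3\sigma,\ |(k_0^{-1}(v-\nn))_+|\geq c\sigma\}.
\]
Fix one such $\psi$, and suppose $\mu\{\widehat\psi\geq m\}\geq p$ for some $m\geq\sigma^n$. It suffices to prove
\begin{equation}\label{goal}
m^n\lesssim p^{-C}\sigma^{n(n-2)}\Lambda .
\end{equation}

\emph{Step 1: many nearly tangent spheres.} Let $e^t=1/(100\sigma)$, and put $h_k=ka_tk_0^{-1}$ and $\Pi_k=h_k\supp\psi$ for $k\in SO(n-1)$. Every $v\in\Pi_k$ satisfies
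\begin{equation}\label{plate}
|v-\nn|\leq\tfrac1{10},\qquad|\langle v,\nn\rangle-1|\leq5\sigma^2,\qquad v=\nn+\ell\,k\xi+O(\sigma)\ \text{ with }c\leq|\ell|\leq1 .
\end{equation}
The second bound follows from \eqref{quadratic}, because $h_k$ fixes $\nn$. By the third, a given $v$ belongs to $\Pi_k$ only for a set of $k$ of Haar probability at most $C\sigma^{n-2}$.

Let $f=\min(1,\widehat\psi/m)$, so $\|f\|_{\Lip}\lesssim\sigma^{-n-1}$. Choose $C_0$ so that, for $h=h_k$, the errors in \eqref{inv} for $f$ and in Lemma \ref{holonomy} for $\psi$ are at most $\sigma^{n+2}$. Then $\int f(xh_k)\,d\mu(x)\geq7p/8$ for every $k$. Put $\Theta(x)=\{k:f(xh_k)\geq p/4\}$. Averaging over $k$ shows that $\Theta(x)$ has probability at least $p/4$ on a set of $x$ of measure at least $3p/8$. Removing $\{D_{\sigma^2}>\Lambda\}$ leaves a set $X_1$ with $\mu(X_1)\geq p/4$. By Lemma \ref{holonomy},
\[
\lambda_x(\Pi_k)\geq cmp\qquad(x\in X_1,\ k\in\Theta(x)).
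\]

The $cp^2$-neighborhood of a proper affine subspace of $\R^{n-1}$ meets $S^{n-2}$ in a set of probability at most $p/8$. Choose $k_1,\dots,k_n\in\Theta(x)$ successively, keeping each $k_ie_1$ at distance at least $cp^2$ from the affine span of the earlier ones. These tuples have probability at least $(p/8)^n$ and satisfy $|\det(\nn,k_1\xi,\dots,k_n\xi)|\geq cp^{2n}$. Since $p^{2n}\geq\sigma^{1/2}$, \eqref{plate} shows that $\Pi_{k_1}\times\dots\times\Pi_{k_n}\subset\mathcal T(\nn)$, where $\Delta=c'p^{2n}$ and
\[
\mathcal T(u)=\bigl\{(v_1,\dots,v_n)\in\mathcal D^n:\ |\langle v_i,u\rangle-1|\leq5\sigma^2,\ |\det(u,v_1,\dots,v_n)|\geq\Delta\bigr\}.
\]
Integrating over the tuples and using the bound on the overlap of the $\Pi_k$, we get
\begin{equation}\label{many}
\lambda_x^{\otimes n}(\mathcal T(\nn))\geq c\,\sigma^{-n(n-2)}m^np^{2n}\qquad(x\in X_1).
\end{equation}

\emph{Step 2: few common tangent spheres.} Let $\Omega_R=\{g:d(o,go)\leq R\}$. The space $X$ is covered by the images of $\lesssim1$ left translates of $\Omega_{1/2}$. After conjugating $\Gamma$, we may therefore assume that $\Omega=\{g\in\Omega_{1/2}:\Gamma g\in X_1\}$ has $\tmu(\Omega)\gtrsim p$. For $g\in\Omega$ and $x=\Gamma g$, the left side of \eqref{many} is at most
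\[
\tmu^{\otimes n}\{(g_i)\in\Omega_2^n:\ (g_i\nn)\in\mathcal T(g\nn)\}.
\]
Integrate over $g\in\Omega$. Since $\tmu(\Omega_2)\lesssim1$, Fubini's theorem gives a tuple $(v_i)$ with $|v_i|\leq C$ for which $Z=\{g\in\Omega:(v_i)\in\mathcal T(g\nn)\}$ satisfies
\begin{equation}\label{lower}
\tmu(Z)\gtrsim\sigma^{-n(n-2)}m^np^{2n+1}.
\end{equation}

Let $u,u'\in Z\nn$. Then $|\langle u'-u,v_i\rangle|\leq10\sigma^2$ for each $i$, and $|\langle u'-u,u\rangle|\leq|u'-u|^2$ by \eqref{quadratic}. Cramer's rule gives
\[
|u'-u|\leq C\Delta^{-1}(\sigma^2+|u'-u|^2).
\]
So either $|u'-u|\geq c\Delta$ or $|u'-u|\leq C\sigma^2/\Delta$. Hence $Z\nn$ is a union of at most $C\Delta^{-2n}$ sets of diameter at most $\sigma^2/2$. If one of these contains $g\nn$ with $g\in Z$, its preimage in $Z$ has measure at most $D_{\sigma^2}(\Gamma g)\leq\Lambda$. Thus $\tmu(Z)\leq C\Delta^{-2n}\Lambda$. With \eqref{lower}, this proves \eqref{goal}.
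\end{proof}

\begin{cor}\label{dimension}
For each $0<s<n$ there are $N,\eta>0$, depending only on $s$ and $n$, such that every $\alpha$-diffuse measure satisfies
\[
\mu\{D_\sigma>\sigma^s\}\leq\sigma^\eta\qquad\text{whenever }\alpha^{1/N}\leq\sigma\leq Q^{-N}.
\]
\end{cor}

\begin{proof}
The hypothesis on $D_{\sigma^2}$ in Lemma \ref{bootstrap} always holds with $\Lambda=Q^C$. Taking $p=\sigma^c$, we find for all small $\sigma\geq\alpha$ that $E_\sigma\leq\sigma^{1/2}$ outside a set of measure $2n\sigma^c$. Sum over the scales $2^j\alpha\leq\sigma$. Outside a set of measure $C\sigma^c$, we get $D_\sigma\leq\alpha^{1/4}+C\sigma^{1/2}\leq\sigma^{1/5}$. This is the case $s=1/5$.

Suppose the statement holds for $s$, and let $s'<s''<n-2+2s/n$. We may enlarge $N$ and decrease $\eta$. Let $\sigma^{10n}\leq\sigma'\leq\sigma$. Apply Lemma \ref{bootstrap} at scale $\sigma'$, with $\Lambda=\sigma'^{\,2s}$ and $p=\sigma'^{\,\eta}$. It gives $E_{\sigma'}\leq\sigma'^{\,s''}$ outside a set of measure $2n\sigma'^{\,\eta}$. The case $s=1/5$ gives $D_{\sigma^{10n}}\leq\sigma^{2n}$ outside a set of measure $\sigma^\eta$. Summing over $\sigma'=2^j\sigma^{10n}$ proves the statement for $s'$. Finally, the iterates of $s\mapsto n-2+2s/n$ increase to $n$.
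\end{proof}

\subsection{A diffuse measure is equidistributed}

\begin{prop}\label{rigid}
There is a $\kappa=\kappa(n)>0$ such that every $\alpha$-diffuse measure satisfies $|\mu(f)-\mu_X(f)|\lesssim\alpha^\kappa\|f\|_{\Lip}$ for all Lipschitz $f$.
\end{prop}

\begin{proof}
Take $N$ and $\eta$ from Corollary \ref{dimension} for $s=n-1/10$, with $N$ large, and put $\delta=\alpha^{1/N}$. We may assume $\delta\leq Q^{-N}$, since otherwise the estimate is trivial. Let $\mu_1$ be the restriction of $\mu$ to $\{D_\delta\leq\delta^s\}$. Then $\mu-\mu_1$ has mass at most $\delta^\eta$. For a function $\omega$ on $G$, write $\omega\cdot f=\int\omega(g)\,g\cdot f\,dg$. Norms and inner products of functions on $X$ refer to $\mu_X$.

\emph{Step 1: an $L^2$ bound.} Let $\omega$ be the density of $bg$, where $b$ is uniform in $\{b\in H:d(o,bo)\leq1/4\}$ and $g$ is independent and uniform in the $c\delta$-ball about the identity of $G$. Since $H$ has codimension $n$, we have $\omega\leq C\delta^{-n}$. On the support of $\omega$ we have $d(o,go)\leq1/2$ and $|g\nn-\nn|\leq\delta/10$.

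With respect to Haar measure, the measure $\Phi\mapsto\mu_1(\omega\cdot\Phi)$ has density $\int\omega(g'^{-1}g)\,d\tmu_1(g')$ at $\Gamma g$. If $g'$ and $g''$ both contribute to this integral, then $d(g'o,g''o)\leq1$ and $|g'^{-1}g''\nn-\nn|\leq\delta$. So the density is at most $C\delta^{-n}\delta^s=C\delta^{-1/10}$. By Cauchy--Schwarz and \eqref{inv}, every Lipschitz function $\Phi$ satisfies
\begin{equation}\label{L2}
|\mu(\Phi)|\lesssim\delta^{-1/20}\|\Phi\|_2+\delta^\eta\|\Phi\|_\infty+\delta\|\Phi\|_{\Lip}.
\end{equation}

\emph{Step 2: almost invariance under $G$.} Identify $\partial\Hn$ with $\R^{n-1}\cup\{\infty\}$ so that $H$ preserves $\{x_{n-1}=0\}$. Let $u_t\in H$ be the translations in the direction $x_1$. Let $V\notin\mathfrak h$ generate the translations in the direction $x_{n-1}$, and let $R$ generate the rotations of the $(x_1,x_{n-1})$-plane. With a suitable sign, $\Ad(u_t)R=R+tV$ and $\Ad(u_t)V=V$. So a smooth function $f$ satisfies $t\,u_t\cdot Vf=u_t\cdot Rf-R(u_t\cdot f)$. Taking the inner product with $Vf$ gives
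\[
t\,(u_t\cdot Vf,\,Vf)=(u_t\cdot Rf,\,Vf)+(u_t\cdot f,\,RVf)=O(\|f\|_{C^2}^2).
\]
Let $T=\delta^{-1/4}$ and $\Phi=\frac1T\int_0^Tu_t\cdot Vf\,dt$. Then
\[
\|\Phi\|_2^2\leq C\,\frac{\log T}{T}\,\|f\|_{C^2}^2,\qquad\|\Phi\|_{\Lip}\leq CT^2\|f\|_{C^2}.
\]
Since $N$ is large, \eqref{inv} gives $|\mu(\Phi)-\mu(Vf)|\leq\delta\|f\|_{C^2}$. As $1/8>1/20$, \eqref{L2} yields $|\mu(Vf)|\lesssim\delta^c\|f\|_{C^2}$.

The $H$-module $\mathfrak g/\mathfrak h\cong\R^{n-1,1}$ is irreducible. So $\mathfrak g$ is spanned by $\mathfrak h$ and finitely many vectors $\Ad(h)V$ with $h\in H$. Using \eqref{inv} again,
\begin{equation}\label{allY}
|\mu(Yf)|\lesssim\delta^c\|f\|_{C^2}\qquad\text{for all unit }Y\in\mathfrak g .
\end{equation}

\emph{Step 3: smoothing.} For $0<\rho\leq1/2$, let $\omega_\rho$ be a smooth probability density on the $\rho$-ball of $G$ with $\|\omega_\rho\|_{C^2}\leq\rho^{-C}$. Define $\phi$ by $(\phi,f)=\mu(\omega_\rho\cdot f)$. For a unit vector $Y\in\mathfrak g$, write $\Ad(g)Y=\sum_ic_i(g)Y_i$ in an orthonormal basis. Then
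\[
(Y\phi,f)=-\mu(\omega_\rho\cdot Yf)=-\sum_i\mu\bigl(Y_i((c_i\omega_\rho)\cdot f)\bigr).
\]
We have $\|(c_i\omega_\rho)\cdot f\|_{C^2}\lesssim\rho^{-C}\|f\|_1$, so \eqref{allY} gives $\|Y\phi\|_\infty\lesssim\delta^c\rho^{-C}$. The function $\phi$ has mean $1$ and $X$ has diameter $\lesssim1$. Hence $\|\phi-1\|_\infty\lesssim\delta^c\rho^{-C}$, and
\[
|\mu(f)-\mu_X(f)|\lesssim(\rho+\delta^c\rho^{-C})\|f\|_{\Lip}.
\]
Take $\rho=\delta^{c/(C+1)}$.
\end{proof}

\subsection{Nearly geodesic hypersurfaces are strongly filling}

\begin{proof}[Proof of Theorem \ref{dense}]
Define $r$ and $\alpha$ by $r^{n+1}=\rho^A$ and $r=\alpha^{2C_0+2}$. For large $A$, Propositions \ref{diffuse} and \ref{rigid} give a probability measure $\mu$ on the image of $FS$ with
\[
|\mu(f)-\mu_X(f)|\leq\rho^{cA-C}\|f\|_{\Lip}.
\]
For $x\in X$ take $f=\max(0,c\rho-d(x,\cdot))$. Then $\|f\|_{\Lip}\leq2$ and $\mu_X(f)\geq\rho^C$, so $\mu(f)>0$ if $A$ is large. Thus $FS$ is $c\rho$-dense in $X$ for any prescribed constant $c$, which gives the first assertion.

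By \eqref{normal}, every unit speed geodesic now has a sheet that satisfies Lemma \ref{crossing} with $\rho/20$ in place of $\rho$. So $S$ is strongly filling. Applying the lemma at midpoints, we see that any two points of $\Hn$ at distance at least $\rho$ are separated by a sheet. This bounds the diameters of the components.
\end{proof}

Theorem \ref{main} follows by taking $\rho=1/Q$. For its second sentence, use the minimal representative from Section \ref{sheets} and enlarge $A$. Corollary \ref{embedded} then follows from Lemma \ref{emb}.

\begin{proof}[Proof of Theorem \ref{equi}]
We may assume that $\alpha=1/\rv(S)$ is small. The measure $\mu_S$ is $H$-invariant. Since $\epsilon=0$, Lemmas \ref{core} and \ref{expansion} apply with arbitrarily small $r$. By local finiteness, we can choose $r\leq\alpha$ so that the members of any core at a point of $\net$ have the same normal. A core then has at most $k_S$ members. Lemma \ref{expansion} gives $m^*(C\alpha)\lesssim\alpha^{1/2}\vol(S)$. Hence
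\[
D_\alpha\lesssim\frac{k_S+\alpha^{1/2}\vol(S)}{\vol(S)}\leq2\alpha^{1/2}.
\]
So $\mu_S$ is $\alpha$-diffuse, and Proposition \ref{rigid} applies.
\end{proof}

\section{From the arithmetic of the ambient manifold to the exceptional hypersurfaces}\label{arith}

\subsection{The proof of Theorem \ref{gap}}

We use two known results. The first is Calabi--Weil local rigidity \cite[Chapters VI and VII]{Rag}: the conjugacy class of the inclusion of a cocompact lattice $\Gamma<SO_0(3,1)$ is open in $\operatorname{Hom}(\Gamma,SO_0(3,1))$, and some conjugate of $\Gamma$ has entries in a number field. The class is also closed, since the representation is irreducible.

The second is due to Jeronimo--Perrucci--Tsigaridas \cite[Theorem 1]{JPT}. Let $\mathcal Z\subset\R^\ell$, $\ell\geq2$, be defined by $m$ polynomial equations and weak inequalities, and let $\Phi$ be a polynomial. Suppose all these polynomials have degree at most an even integer $D$ and integer coefficients of absolute value at most $E$, where $E\geq2\ell+2m$. Then the minimum of $\Phi$ on a compact connected component of $\mathcal Z$ is either zero or at least $(2^{4-\ell/2}ED^\ell)^{-\ell2^\ell D^\ell}$ in absolute value.

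\begin{proof}[Proof of Theorem \ref{gap}]
Take a $(1+\epsilon_0)$-quasi-Fuchsian class that is not strongly filling, and a minimal surface $S$ of least genus in it. Then $S$ is $\epsilon$-geodesic with $\epsilon=C\epsilon_0$, and it has area $\lesssim1$ by Theorem \ref{main}. Let $P$ be the sheet preserved by $\pi_1(S)$. For $p\in P$, put
\[
\Sigma(p,T)=\{\gamma\in\pi_1(S):d(p,\gamma p)\leq T\},
\]
and let $F(p,T)\subset\R^{3,1}$ be the space of vectors fixed by $\Sigma(p,T)$.

The intrinsic ball of radius $T/2\geq1$ about $p$ has area at least $ce^{T/2}$. So it contains $\gtrsim e^{T/2}$ points of one orbit, and $|\Sigma(p,T)|\gtrsim e^{T/2}$. A cyclic group contains at most $1+TQ$ elements of $\Sigma(p,T)$. Hence for $T=C\log Q$ this set generates a nonelementary group. It follows that $F(p,T)$ is zero or a spacelike line.

Suppose $F(p,T+2)\neq0$ for every $p$. If $d(p,p')\leq1$, then $\Sigma(p',T)\subset\Sigma(p,T+2)$, so $F(p',T)=F(p,T+2)=F(p,T)$. This line is therefore independent of $p$, and by equivariance $\pi_1(S)$ preserves it. So the class is totally geodesic.

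It remains to rule out $F(p,T+2)=0$. By \eqref{normal}, the vector $v=\nu_P(p)$ satisfies
\begin{equation}\label{almostfixed}
|v|_p=1,\qquad|\gamma v-v|_p\lesssim\epsilon\quad\text{for }\gamma\in\Sigma(p,T+2).
\end{equation}

For part (2), let $O(\cdot)$ depend on $M_0$, and assume that $\pi_1(M_0)$ has entries in a number field. Translating by this group, we may assume $d(o,p)=O(1)$. The elements of $\Sigma(p,T+2)$ then have word length $O(T)$ in $\pi_1(M_0)$. Stack the matrices $\gamma-1$. Each $4\times4$ minor of the resulting matrix has denominator and all conjugates bounded by $e^{O(T)}$. So it is zero or has absolute value at least $e^{-O(T)}$. If $F(p,T+2)=0$, some minor is nonzero. Cramer's rule and \eqref{almostfixed} then give $\epsilon\geq Q^{-O(1)}$. Since $Q\leq d\,Q(M_0)$, this is impossible for large $B$.

For part (1), conjugate $\Gamma$ so that $p=o$. Cover $M$ by $\lesssim1$ balls of radius $1/(10Q)$. The nerve gives a presentation of $\Gamma$ with $\lesssim1$ generators and $\lesssim1$ relations, each of length at most $3$. Each generator moves $o$ a distance $\lesssim1$, so its entries are bounded by an integer $E_0\leq\exp(Q^C)$. The set $\Sigma(p,T+2)$ has $\lesssim1$ elements, each of word length $\lesssim1$.

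Let $\mathcal Z$ be the compact set of pairs $(\varrho,w)$, where $|w|=1$ and $\varrho:\Gamma\to O(3,1)$ is a homomorphism sending the generators to matrices with entries bounded by $E_0$. Put
\[
\Phi(\varrho,w)=\sum_{\gamma\in\Sigma(p,T+2)}|\varrho(\gamma)w-w|^2 .
\]
On the component of $(\mathrm{id},v)$, every $\varrho$ is conjugate to the inclusion. If $F(p,T+2)=0$, then $\Phi$ is positive on this component. We apply \cite{JPT} with $\ell,m,D,\log E\lesssim1$ and get $\Phi(\mathrm{id},v)\geq\exp(-\exp(Q^C))$. For large $A$ this contradicts \eqref{almostfixed}.
\end{proof}

\subsection{The polynomial bounds are necessary}

Leininger \cite{Lei} constructs embedded surfaces of small curvature in varying $3$-manifolds. Han--Jiang \cite{HJ} construct nearly geodesic hypersurfaces by cutting and regluing totally geodesic ones that meet at a small angle. We use the latter idea while controlling the degree of the cover. The separation of hyperplanes by congruences is as in Belolipetsky--Thomson \cite{BT}, and the control of intersection signs follows an idea of Millson--Raghunathan \cite{MR}.

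\begin{proof}[Proof of Theorem \ref{sharp}]
In this proof $\langle\cdot,\cdot\rangle$ is the form $-\sqrt2x_0^2+x_1^2+\dots+x_n^2$ over $\mathcal O=\Z[\sqrt2]$. Its Galois conjugate is positive definite. Let $\Gamma_q$ be the principal congruence subgroup of level $q\geq3$ in the group of $\mathcal O$-points of the identity component of its orthogonal group. This is a torsion-free cocompact lattice. Writing $\bar x$ for the Galois conjugate, we have
\begin{equation}\label{norm}
|x\bar x|\geq q^2\qquad\text{for }0\neq x\in q\mathcal O .
\end{equation}
By Chevalley's theorem \cite{Che}, there is a $q_0\geq3$ such that every unit of $\Z[2^{1/4}]$ congruent to $1$ modulo $q_0$ is a square in $\mathbb Q(2^{1/4})$, hence positive. Let $N$ be a large integer, $q=q_0N^3$, and $M=\Gamma_q\backslash\Hn$. This covers $\Gamma_{q_0}\backslash\Hn$ with degree at most $q^C$, so $Q\leq N^C$.

\emph{Two totally geodesic hypersurfaces.} Put $v_1=e_1$ and $v_2=Ne_1+e_2$. For $u\in\Gamma_qv_i$ and $u'\in\Gamma_qv_j$, the difference $\langle u,u'\rangle-\langle v_i,v_j\rangle$ lies in $q\mathcal O$. Its conjugate has absolute value at most $4N^2$, by Cauchy--Schwarz. By \eqref{norm}, either the difference is zero, or it is at least $N^4/4$ in absolute value and the hyperplanes $u^\perp$ and $u'^\perp$ are more than $10$ apart. If it is zero and $i=j$, definiteness of the conjugate form gives $u=u'$.

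Therefore $v_1^\perp$ and $v_2^\perp$ project to closed embedded co-oriented hypersurfaces $S_1$ and $S_2$. Along $Z=S_1\cap S_2$ their normals make the angle $\arctan(1/N)$. The $3$-neighborhood of $Z$ is embedded and meets no other part of $S_1\cup S_2$.

By \eqref{norm}, every $\gamma\neq1$ in $\Gamma_q$ has an entry of size at least $cq^2$. So the injectivity radius at the point $2^{-1/4}e_0$ is at least $\log q-C$, and $\vol(S_1)\geq cq$. With Lemma \ref{emb}, this proves (1). It also shows that $Q\to\infty$.

\emph{A loop that crosses $Z$ in one direction only.} The line $\Hn\cap\operatorname{span}(e_0,e_2)$ is defined over $\mathcal O$, so it projects to a closed geodesic $\ell\subset S_1$. It crosses $v_2^\perp$. Suppose it meets $u^\perp$, where $u\in\Gamma_qv_2$. Then $\langle u,e_1\rangle=N$, so
\[
u=ye_0+Ne_1+xe_2+w,\qquad x^2-\sqrt2y^2+\langle w,w\rangle=1,
\]
where $w\in\operatorname{span}(e_3,\dots,e_n)$, and $x\equiv1$ and $y\equiv0$ modulo $q$. Since the line meets $u^\perp$ and $x\neq0$, we have $x^2-\sqrt2y^2>0$. Each coordinate of $w$ thus has absolute value less than $1$, and its conjugate has absolute value at most $1$. So $w=0$. The numbers $x\pm2^{1/4}y$ are then units congruent to $1$ modulo $q_0$. They are positive, so $x>0$. The sign of $x$ is the sign of the crossing. Hence $\ell$ crosses $Z$ some number $j\geq1$ of times, always in the same direction.

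\emph{Cutting and pasting.} Near $Z$, the hypersurface $S_2$ is the normal graph over $S_1$ of $h(s)=\operatorname{artanh}(N^{-1}\sinh s)$, where $s\in[-2,2]$ is the signed distance to $Z$ in $S_1$. Take $k$ parallel copies of $S_1$ at heights $0<h_1<\dots<h_k$, so close to $S_1$ that they meet $S_2$ only over $|s|<1/2$. Choose smooth functions $h_-<h_1$ and $h_+>h_k$ on $[-2,2]$, of $C^2$-norm at most $C/N$, with $h_-=h$ on $[-2,-1]$ and $h_+=h$ on $[1,2]$. Over $|s|\leq1$, use a fixed cutoff function of $s$ to interpolate term by term between the increasing lists
\[
(h_-,h_1,\dots,h_k)\qquad\text{and}\qquad(h_1,\dots,h_k,h_+).
\]
The resulting graphs are disjoint. Together with the unchanged pieces they form a closed embedded co-oriented submanifold, with principal curvatures at most $C/N$ in absolute value.

Follow $\ell$ in this submanifold, starting at height $h_1$ and oriented so that $s$ increases at the crossings. Each crossing moves us from height $h_i$ to height $h_{i+1}$. So one component contains at least $k/j-1$ parallel copies of a fixed disk in $S_1$. By Lemma \ref{emb}, its reduced volume tends to infinity with $k$, and it is not filling. Since $Q\leq N^C$, we have $C/N\leq Q^{-a}$ for some $a=a(n)>0$ and all large $N$. This proves (2).
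\end{proof}

\begin{thebibliography}{EMMV20}
\small
\bibitem[AlA]{AA} F. Al Assal, \emph{Limits of asymptotically Fuchsian surfaces in a closed hyperbolic $3$-manifold}, preprint.
\bibitem[AL25]{AL} F. Al Assal and B. Lowe, \emph{Asymptotically geodesic surfaces}, arXiv:2502.17303.
\bibitem[BFMS21]{BFMS} U. Bader, D. Fisher, N. Miller and M. Stover, \emph{Arithmeticity, superrigidity, and totally geodesic submanifolds}, Ann. of Math. 193 (2021).
\bibitem[BT11]{BT} M. Belolipetsky and S. Thomson, \emph{Systoles of hyperbolic manifolds}, Algebr. Geom. Topol. 11 (2011).
\bibitem[Che51]{Che} C. Chevalley, \emph{Deux th\'eor\`emes d'arithm\'etique}, J. Math. Soc. Japan 3 (1951).
\bibitem[EMMV20]{EMMV} M. Einsiedler, G. Margulis, A. Mohammadi and A. Venkatesh, \emph{Effective equidistribution and property $(\tau)$}, J. Amer. Math. Soc. 33 (2020).
\bibitem[EMV09]{EMV} M. Einsiedler, G. Margulis and A. Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. 177 (2009).
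\bibitem[ES22]{ES} C. El Emam and A. Seppi, \emph{On the Gauss map of equivariant immersions in hyperbolic space}, J. Topol. 15 (2022).
\bibitem[Eps86]{Eps} C. Epstein, \emph{The hyperbolic Gauss map and quasiconformal reflections}, J. Reine Angew. Math. 372 (1986).
\bibitem[Han25]{Han} X. H. Han, \emph{Nearly geodesic surfaces are filling}, arXiv:2502.01134.
\bibitem[HJ26]{HJ} X. H. Han and R. Jiang, \emph{Asymptotically geodesic hypersurfaces and the fundamental groups of hyperbolic manifolds}, arXiv:2603.24869.
\bibitem[JPT13]{JPT} G. Jeronimo, D. Perrucci and E. Tsigaridas, \emph{On the minimum of a polynomial function on a basic closed semialgebraic set and applications}, SIAM J. Optim. 23 (2013).
\bibitem[KW99]{KW} L. Kolasa and T. Wolff, \emph{On some variants of the Kakeya problem}, Pacific J. Math. 190 (1999).
\bibitem[Lei06]{Lei} C. Leininger, \emph{Small curvature surfaces in hyperbolic $3$-manifolds}, J. Knot Theory Ramifications 15 (2006).
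\bibitem[LM23]{LM} E. Lindenstrauss and A. Mohammadi, \emph{Polynomial effective density in quotients of $\mathbb H^3$ and $\mathbb H^2\times\mathbb H^2$}, Invent. Math. 231 (2023).
\bibitem[MM22]{MM} G. Margulis and A. Mohammadi, \emph{Arithmeticity of hyperbolic $3$-manifolds containing infinitely many totally geodesic surfaces}, Ergodic Theory Dynam. Systems 42 (2022).
\bibitem[Mar87]{Mar} J. Marstrand, \emph{Packing circles in the plane}, Proc. London Math. Soc. 55 (1987).
\bibitem[MR81]{MR} J. Millson and M. S. Raghunathan, \emph{Geometric construction of cohomology for arithmetic groups I}, Proc. Indian Acad. Sci. Math. Sci. 90 (1981).
\bibitem[MO23]{MO} A. Mohammadi and H. Oh, \emph{Isolations of geodesic planes in the frame bundle of a hyperbolic $3$-manifold}, Compos. Math. 159 (2023).
\bibitem[OS25]{OS} K. W. Ohm and A. Sanchez, \emph{Quantitative finiteness of hyperplanes in hybrid manifolds}, arXiv:2506.14478.
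\bibitem[Rag72]{Rag} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.
\bibitem[RS99]{RS} J. H. Rubinstein and M. Sageev, \emph{Intersection patterns of essential surfaces in $3$-manifolds}, Topology 38 (1999).
\bibitem[SU82]{SU} J. Sacks and K. Uhlenbeck, \emph{Minimal immersions of closed Riemann surfaces}, Trans. Amer. Math. Soc. 271 (1982).
\bibitem[SY79]{SY} R. Schoen and S.-T. Yau, \emph{Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature}, Ann. of Math. 110 (1979).
\bibitem[Sep16]{Sep} A. Seppi, \emph{Minimal discs in hyperbolic space bounded by a quasicircle at infinity}, Comment. Math. Helv. 91 (2016).
\end{thebibliography}

\end{document}
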